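\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem{Problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{Notation}[thm]{Notation}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}

\begin{document}
\title{Pfaff's problem for differential forms of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pfaff proved that a general $1$-form in $n$ variables is a sum of $\lceil n/2\rceil$ terms $a\,df$. We solve the same problem in every degree. A general holomorphic $k$-form is locally a sum of $\lceil\frac1{k+1}\binom nk\rceil$ terms $a\,df_1\wedge\dots\wedge df_k$, a general closed one is a sum of $\lceil\frac1n\binom nk\rceil$ terms $df_1\wedge\dots\wedge df_k$, and both numbers are optimal for all $n$ and $k$. We also prove that slightly shorter generic sums determine their summands.
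\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\omega$ be a holomorphic $k$-form on a domain of $\C^n$. A \emph{monomial} is a form $a\,df_1\wedge\dots\wedge df_k$ with $a,f_1,\dots,f_k$ holomorphic, and a \emph{closed monomial} is a form $df_1\wedge\dots\wedge df_k$. In coordinates $\omega$ is a sum of $\binom nk$ monomials, but a better choice of the functions gives shorter expressions.

In 1815 J.~F.~Pfaff \cite{Pfa15} showed that $\lceil n/2\rceil$ monomials suffice for a general $1$-form. His theory was completed by Frobenius \cite{Fro77} and Darboux \cite{Dar82}, and it includes the fact that a general closed $2$-form is a sum of $\lfloor n/2\rfloor$ closed monomials. We refer to \cite{Gou22} for the classical developments. In arbitrary degree the question reads as follows.

\begin{Problem}\label{prob}
How many monomials are needed to write a general $k$-form locally? How many closed monomials are needed for a general closed $k$-form?
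\end{Problem}

The answer is classical for $k\in\{1,n-1,n\}$, and for closed forms also for $k=2$. For closed forms the Poincar\'e lemma gives the upper bound $\binom{n-1}{k-1}$. A sum of $h$ closed monomials is the pull-back of a standard constant $k$-form in $kh$ variables. From this viewpoint Gromov \cite[Section 3.4.1]{Gro86} and L\^e \cite{Le08} proved global existence theorems in the smooth category. They work with maps at which the linearized equation can be solved algebraically, and this forces $kh\geq\binom n{k-1}$. We are not aware of a solution of Problem~\ref{prob} for all $n$ in any degree beyond the classical ones.

We say that a statement holds for a \emph{general} $k$-form if there is a non-zero polynomial $\Delta$ in the coefficients of $\omega$ and their derivatives such that it holds whenever $\Delta(\omega)\not\equiv0$. For closed forms we ask that $\Delta$ does not vanish on all of them. Our first results settle Problem~\ref{prob}.

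\begin{thm}\label{mainA}
Let $1\leq k\leq n$. A general holomorphic $k$-form on a domain $U\subset\C^n$ is a sum of
$$\left\lceil\frac1{k+1}\binom nk\right\rceil$$
monomials near every point of a dense open subset of $U$. It is not a sum of fewer monomials on any open subset.
\end{thm}

\begin{thm}\label{mainB}
Let $2\leq k\leq n$. A general closed holomorphic $k$-form on a domain $U\subset\C^n$ is a sum of
$$\left\lceil\frac1n\binom nk\right\rceil$$
closed monomials near every point of a dense open subset of $U$. It is not a sum of fewer closed monomials on any open subset.
\end{thm}

For instance, a general $2$-form needs $\lceil n(n-1)/6\rceil$ monomials, although its value at each point is a sum of $\lfloor n/2\rfloor$ decomposable tensors.

The lower bounds come from counting functions, and the content of the theorems is that this count is always attained. They are differential counterparts of the Alexander--Hirschowitz theorem \cite{AH95}, with no exceptional cases. It is not enough to look at the symbol of the equations, which is degenerate for $k=n-2$, see Remark~\ref{rem:symbol}.

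The normal forms of Pfaff and Darboux are far from unique, since they can be moved by contact and symplectic transformations. In higher degree the behavior is the opposite.

\begin{thm}\label{mainC}
Let $2\leq k\leq n-2$, and let $\omega=\omega_1+\dots+\omega_h$ be a sum of monomials on a domain $U\subset\C^n$. Assume that
\begin{itemize}
\item[-] the functions defining $\omega_1,\dots,\omega_h$, together with all their derivatives, are algebraically independent over $\C$;
\item[-] $h\leq\left\lfloor\frac1{k+1}\binom nk\right\rfloor-k(n-k)$.
\end{itemize}
Then, up to the order of the summands, this is the only expression of $\omega$ as a sum of $h$ monomials on any subdomain of $U$. The same holds for closed monomials if $h\leq\left\lfloor\frac1n\binom nk\right\rfloor-k(n-k)$.
\end{thm}

Such a form therefore carries $h$ canonical foliations. For fixed $k\geq2$ ($k\geq3$ in the closed case) and $n\to\infty$, the bound on $h$ is asymptotically optimal. We do not decide uniqueness for the remaining values of $h$ below the generic one, of which there are at most $k(n-k)$.

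The existence theorems rest on a differential version of Terracini's lemma \cite{Ter11} and on a variant of the Horace method \cite{Hir85}, carried out over a skew field. Theorem~\ref{mainC} uses tangential contact loci as in \cite{CO12}. The principle that non-defectiveness for more summands implies identifiability is due, for projective varieties, to Casarotti--Mella \cite{CM23} and Massarenti--Mella \cite{MM24}. Their theorems do not apply to spaces of functions, and we prove what we need by a stationarity argument of the kind used in \cite{Adl87,BC23}.

\subsection*{Organization of the paper}
We work over $\C$, and we make no claim about smooth or real forms. Elements of a differential field are \emph{independent} if they and all their derivatives are algebraically independent over $\C$. We use the basic properties of the differential transcendence degree \cite[Chapter II]{Kol73}. Theorems~\ref{mainA} and~\ref{mainB} are proved in Section~\ref{sec2}, and Theorem~\ref{mainC} in Section~\ref{sec3}. Section~\ref{sec4} deals with other tensor fields.

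\section{The number of monomials of a general form}\label{sec2}

Let $V$ be the complex vector space with basis $dx_1,\dots,dx_n$, and let $Q$ be the skew field of fractions of the Weyl algebra $\C[x_1,\dots,x_n][\partial_1,\dots,\partial_n]$. We regard $W=\Lambda^kV\otimes Q$ as a right $Q$-vector space of columns. Recall that over a skew field the right column rank of a matrix equals its left row rank, and is unchanged by extension of scalars. Set
$$q=n-k,\qquad \rho(n,k)=\frac1{k+1}\binom nk .$$
For $q\geq1$ we have $\rho(n,k)=\frac1q\binom n{q-1}$.

\begin{Definition}\label{def:block}
For $\gamma\in\C^n$, $\mu\in\C$ and $\lambda\in V$ set
$$\nabla=\lambda+\sum_{s=1}^n\gamma_s\,dx_s\otimes(\partial_s+\mu x_s)\in V\otimes Q.$$
Given $\ell_1,\dots,\ell_k\in V$, the \emph{block} $B(\ell_1,\dots,\ell_k;\nabla)$ consists of $k+1$ vectors of $W$: the product $\ell_1\wedge\dots\wedge\ell_k$, and the $k$ products obtained from it by replacing one factor with $\nabla$.

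A \emph{configuration} is a collection of blocks with a common $\gamma$, each with its own $\mu,\lambda,\ell_1,\dots,\ell_k$. Its \emph{rank} is the dimension of the span of its vectors.
\end{Definition}

By the \emph{generic sum} of $h$ monomials we mean $\sum_{i=1}^ha_i\,df_{i1}\wedge\dots\wedge df_{ik}$, where the $a_i,f_{ij}$ are differential indeterminates. Blocks play the role of tangent spaces in the following form of Terracini's lemma.

\begin{Lemma}\label{terracini}
Assume that a configuration of $h$ blocks with $\gamma\in(\C^*)^n$ has rank $\varrho$. Then some $\varrho$ coefficients of the generic sum of $h$ monomials are independent. This remains true if the $a_i,f_{ij}$ depend on further variables, which $d$ treats as parameters, and derivatives in those variables are allowed as well.
\end{Lemma}
\begin{proof}
After a diagonal automorphism of $V$ we may assume that $\gamma=(1,\dots,1)$. Choose $\varrho$ linearly independent rows of the matrix of the configuration, indexed by a set $\mathcal S$, and let $L$ be the matrix they form. It has a right inverse over $Q$. Hence $LG=pI$ for a matrix $G$ over the Weyl algebra and an operator $p\neq0$.

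For a tuple $u=(a_i,f_{ij})$ of entire functions let $\omega(u)$ be the corresponding sum, and let $L_u$ be the linearization at $u$ of the map $u\mapsto(\omega(u)_S)_{S\in\mathcal S}$. Define $u^0$ by
$$df_{ij}=\ell_{ij},\qquad a_i=e^{-\phi_i},\qquad d\phi_i=\lambda_i+\mu_i\sum_sx_s\,dx_s.$$
Since $a_i\,d(e^{\phi_i}v)=\nabla_iv$, the matrix $L$ is obtained from $L_{u^0}$ by multiplying the column of $f_{ij}$ on the right by $e^{\phi_i}$.

Suppose that the coefficients indexed by $\mathcal S$ satisfy a non-zero polynomial relation $\Theta$, in variables $y_{S,\nu}$ standing for $\partial^\nu\omega_S$. Take $\Theta$ of least degree. Linearizing the identity $\Theta(\omega(u))=0$ gives $A_uL_u=0$, where $A_u$ is the row with entries
$$\sum_\nu\frac{\partial\Theta}{\partial y_{S,\nu}}(\omega(u))\,\partial^\nu .$$
By minimality $A_{u^1}\neq0$ for some tuple of polynomials $u^1$. Along the line $u=u^0+t(u^1-u^0)$ both $A_u$ and $L_u$ are polynomial in $t$. The lowest non-zero coefficient $A$ of $A_u$ satisfies $AL_{u^0}=0$. Therefore $AL=0$ and $Ap=0$. This is impossible, since differential operators with entire coefficients form a domain. Further variables do not affect the argument.
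\end{proof}

We need three elementary facts on specialization. The variables $t,t_i$ are central.

\begin{Lemma}\label{spec}
The following hold.
\begin{itemize}
\item[(a)] The rank of a matrix over $Q[t_1,\dots,t_m]$, as a function on $\C^m$, attains its maximum on a non-empty Zariski open set.
\item[(b)] Let $v_1(t),\dots,v_m(t)\in Q[t]^N$ be linearly independent at some $t\in\C$. There are $v_1'(t),\dots,v_m'(t)\in Q[t]^N$ with the same span for every $t\neq0$, such that the $v_i'(0)$ are linearly independent and their span contains the $v_i(0)$.
\item[(c)] Let $k\geq1$, let $H\subsetneq W$ be a subspace, and fix $\gamma,\mu$. For general $\lambda,\ell_1,\dots,\ell_k$, neither $\ell_1\wedge\dots\wedge\ell_k$ nor $\nabla\wedge\ell_2\wedge\dots\wedge\ell_k$ lies in $H$.
\end{itemize}
\end{Lemma}
\begin{proof}
Vectors that are linearly independent at one point are linearly independent over the polynomial ring, as one sees from the lowest order terms of a relation at that point.

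For (a), take a point of maximal rank and a largest square submatrix $M$ that is invertible there. The ring $Q[t_1,\dots,t_m]$ is a Noetherian domain, so $MG=pI$ for a polynomial matrix $G$ and a polynomial $p\neq0$. Then $M$ is invertible on the non-empty Zariski open set $\{p\neq0\}$.

For (b), suppose that $\sum v_i(0)c_i=0$ with, say, $c_1=1$. Replacing $v_1$ with $t^{-1}\sum v_ic_i$ strictly enlarges the $Q[t]$-module generated by the $v_i$, and does not change their span for $t\neq0$. The process stops because $Q[t]^N$ is Noetherian.

For (c), note that the vectors $\ell_1\wedge\dots\wedge\ell_k$ span $W$, and that each of them is the difference of two vectors of the second kind. Then apply (a).
\end{proof}

\begin{Notation}
We denote by $P(n,k)$ the statement that, for every $h$, a general configuration of $h$ blocks has rank $\min\{h(k+1),\binom nk\}$. By Lemma~\ref{spec}(a) it suffices to exhibit one such configuration for $h=\lfloor\rho(n,k)\rfloor$ and one for $h=\lceil\rho(n,k)\rceil$.

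We call $\nabla\wedge\ell_2\wedge\dots\wedge\ell_k$ a \emph{single}. If $P(n,k)$ holds then, by Lemma~\ref{spec}(c), $h$ general blocks and $m$ general singles with a common general $\gamma$ have rank $\min\{h(k+1)+m,\binom nk\}$.
\end{Notation}

The next case is the one where non-commutativity is needed.

\begin{Proposition}\label{codeg2}
If $n=2h\geq4$ then $P(n,n-2)$ holds.
\end{Proposition}
\begin{proof}
Here $\rho(n,n-2)=h$. Identify $\Lambda^{n-2}V$ with $\Lambda^2V^*$. Let $P_i\subset V^*$ be the plane annihilated by $\ell_{i1},\dots,\ell_{ik}$, and let $p_1,p_2$ be a basis of $P_i$. The wedge product with $\nabla_i$ becomes a contraction, so the $i$-th block spans the same space as $p_1\wedge p_2$ and the vectors
$$v\wedge\xi_i\quad(v\in V^*),\qquad\text{where }\ \xi_i=p_1\nabla_i(p_2)-p_2\nabla_i(p_1)\in P_i\otimes Q.$$
Take $\gamma=(1,\dots,1)$, distinct $\mu_i$, and general planes $P_i$. Then $V^*=\bigoplus P_i$, and the standard bilinear form pairs $P_i$ and $P_j$ perfectly. It suffices to show, for $i\neq j$, that $\xi_i\otimes P_j$ and $P_i\otimes\xi_j$ span the $4$-dimensional space $P_i\otimes P_j\otimes Q$.

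Write $\xi_i=p_1A_1+p_2A_2$ and $\xi_j=p_1'B_1+p_2'B_2$. We have
$$[\nabla_i(p),\nabla_j(p')]=(\mu_j-\mu_i)\langle p,p'\rangle .$$
Hence $[A_1,A_2]=[B_1,B_2]=0$, and the commutators $[A_s,B_t]$ form an invertible constant matrix. We choose the basis $p_1',p_2'$ of $P_j$ so that this matrix is the identity.

A linear relation among our four vectors is a solution in $Q$ of
$$A_su_t+B_tv_s=0,\qquad s,t\in\{1,2\}.$$
It satisfies $B_2A_su_1=B_1A_su_2$ for $s=1,2$. Setting $z=B_2u_1-B_1u_2$ we get $A_1z=-u_2$ and $A_2z=u_1$, so that
$$(B_1A_1+B_2A_2-1)z=0.$$
The first factor is non-zero, since it does not commute with $A_1$. Thus $z=0$, and then $u_1=u_2=v_1=v_2=0$.
\end{proof}

\begin{Remark}\label{rem:symbol}
If the $\nabla_i$ are replaced by covectors, then $\xi_i\otimes\xi_j$ lies in both $\xi_i\otimes P_j$ and $P_i\otimes\xi_j$, and the rank drops by $\binom h2$. The missing directions come from the second derivatives of $\log(a_i/a_j)$.
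\end{Remark}

The induction requires the following numerical lemma. Braces denote the fractional part.

\begin{Lemma}\label{num}
Let $k\geq2$ and $q\geq3$. Set $\rho_1=\rho(n-1,k-1)$, $\rho_2=\rho(n-2,k-2)$ and $\delta=\rho_1-\rho_2$, and assume that $\rho_1$ is not an integer. Then the integers
$$s=\lfloor\rho_1\rfloor,\qquad r=\binom{n-1}{k-1}-ks,\qquad m=\lfloor\delta\rfloor,\qquad c=\binom{n-2}{k-1}-km$$
satisfy $0\leq r\leq m$, $\rho_2\leq c\leq s$ and $s+m\leq\lfloor\rho(n,k)\rfloor$.
\end{Lemma}
\begin{proof}
Pascal's rule gives $\delta=\frac1q\binom{n-2}{q-2}$ and $\binom{n-2}{k-1}=k\delta+\rho_2$. Hence $r=k\{\rho_1\}$ and $c=\rho_2+k\{\delta\}$. For the first two assertions it is therefore enough to show that $k\{\rho_1\}\leq\delta$ and $k\{\delta\}\leq\delta$.

Let $q=3$. Since $\rho_1=(n-1)(n-2)/6$ is not an integer, $3$ divides $n$. Both fractional parts then equal $1/3$, while $\delta=(k+1)/3$.

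Let $q\geq4$. Both fractional parts are at most $(q-1)/q$, so it suffices to check that
$$k(q-1)\leq\binom{k+q-2}k .$$
For $q=4$ the difference between the two sides is $(k-1)(k-2)/2\geq0$. When $q$ grows by one, the left side is multiplied by $q/(q-1)$ and the right side by $(k+q-1)/(q-1)$.

Finally, $\rho(n,k)-\rho_1=\frac1q\binom{n-1}{q-2}\geq\delta$, which gives the last assertion.
\end{proof}

\begin{thm}\label{nondef}
The statement $P(n,k)$ holds for all $0\leq k\leq n$. Consequently, some $\min\{h(k+1),\binom nk\}$ coefficients of the generic sum of $h$ monomials are independent, also in the presence of further variables.
\end{thm}
\begin{proof}
The second assertion follows from the first and Lemma~\ref{terracini}. If $k=0$ or $q\leq1$, one general block with $\gamma=0$ spans $W$. We assume that $k\geq1$ and $q\geq2$, and argue by induction on $n$. Write $\alpha=dx_n$ and $\beta=dx_{n-1}$, and let $V'$ and $V''$ be spanned by the first $n-1$ and the first $n-2$ of the $dx_i$. Fix $h\geq\lfloor\rho(n,k)\rfloor$.

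\smallskip
\emph{First, assume that $s=\rho(n-1,k-1)$ is an integer.} Take $\gamma_n=0$, $s$ blocks $B(\alpha,\ell_2,\dots,\ell_k;\nabla)$ and $h-s$ blocks $B(\ell_1,\dots,\ell_k;\nabla)$, where all the $\ell_j$ and $\lambda$ are general in $V'$.

Each of the first $s$ blocks consists of the product of $\alpha$ with a block of degree $k-1$, together with a single in $\Lambda^kV'\otimes Q$. By $P(n-1,k-1)$ and $P(n-1,k)$ the rank is
$$\binom{n-1}{k-1}+\min\left\{(h-s)(k+1)+s,\binom{n-1}k\right\}.$$
This is the required number, because $sk=\binom{n-1}{k-1}$.

This case includes $k=1$, and also $q=2$ with $n$ odd. By Proposition~\ref{codeg2} we are left with the situation of Lemma~\ref{num}.

\smallskip
\emph{Now, let $s,r,m,c$ be as in Lemma~\ref{num}.} Decompose
$$W=W_{\alpha\beta}\oplus W_\alpha\oplus W_\beta\oplus W_0$$
according to which of $\alpha,\beta$ divide a basis vector. We construct a family of configurations depending on $t\in\C$, with
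$$\gamma(t)=(\gamma_1,\dots,\gamma_{n-2},t\gamma_{n-1},0)$$
and general $\gamma_i$. At $t=0$ it consists of
\begin{itemize}
\item[(1)] $c$ blocks $B(\alpha,\beta,\ell_3,\dots,\ell_k;\nabla)$;
\item[(2)] $s-c$ blocks $B(\alpha,\ell_2,\dots,\ell_k;\nabla)$;
\item[(3)] $r$ blocks $B(\beta,\ell_2,\dots,\ell_k;\nabla+\alpha)$;
\item[(4)] $m-r$ blocks $B(\beta,\ell_2,\dots,\ell_k;\nabla)$;
\item[(5)] $h-s-m$ blocks $B(\ell_1,\dots,\ell_k;\nabla)$.
\end{itemize}
Here each block has its own general $\mu$, and its own general $\ell_j,\lambda\in V''$.

In the blocks of types (1) and (2) we keep the first entry equal to $\alpha$. We let their other data move linearly in $t$, so that at $t=1$ they are general data in $V'$. By $P(n-1,k-1)$, the $sk$ vectors of these blocks that contain the factor $\alpha$ are linearly independent at $t=1$. Lemma~\ref{spec}(b) gives a limit of their span,
$$H\subset W_{\alpha\beta}\oplus W_\alpha,$$
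which has codimension $r$ and contains their values at $t=0$.

The data $\mu,\lambda,\ell_j$ of the remaining blocks do not depend on $t$, and we choose them general after $H$ has been fixed. Let $\Sigma$ be the span of $H$ and of all the blocks at $t=0$. By Lemma~\ref{spec}(a) and (b), the rank for general $t$ is at least $\dim\Sigma$. We estimate $\dim\Sigma$ one summand at a time.

Since $c\geq\rho(n-2,k-2)$, the blocks of type (1) and $P(n-2,k-2)$ yield $W_{\alpha\beta}\subset H$. In particular $H\cap W_\alpha$ has codimension $r$ in $W_\alpha$.

Modulo $W_{\alpha\beta}$, types (3) and (4) supply the products of $\beta$ with $m$ general blocks of degree $k-1$ in $V''$. Type (1) supplies the products of $\beta$ with $c$ general singles. Since $mk+c=\dim W_\beta$, the statement $P(n-2,k-1)$ yields $W_\beta\subset\Sigma$.

Each block of type (3) contains $(\nabla+\alpha)\wedge\ell_2\wedge\dots\wedge\ell_k$, which is congruent to $\alpha\wedge\ell_2\wedge\dots\wedge\ell_k$ modulo $W_0$. By Lemma~\ref{spec}(c) these $r$ vectors and $H\cap W_\alpha$ span $W_\alpha$. So $\Sigma+W_0=W$, that is,
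$$\dim\Sigma=(sk+r+mk+c)+\dim(\Sigma\cap W_0).$$

Finally, $\Sigma\cap W_0$ contains the blocks of type (5), and one general single for each block of type (2) or (4). The number of these vectors is
$$(h-s-m)(k+1)+(s-c)+(m-r)=h(k+1)-(sk+r+mk+c).$$
By $P(n-2,k)$ they are linearly independent or they span $W_0$. Hence $\dim\Sigma\geq\min\{h(k+1),\binom nk\}$.
\end{proof}

To pass to holomorphic solutions we use two known results on rings with finitely many commuting derivations in characteristic zero. All homomorphisms are differential.

\begin{Lemma}\label{diffalg}
The following hold.
\begin{itemize}
\item[(a)] Let $R\subset S$ be differential domains, with $S$ differentially finitely generated over $R$. There is a non-zero $\Delta\in R$ such that every homomorphism from $R$ to a differentially closed field that does not kill $\Delta$ extends to $S$.
\item[(b)] Let $K$ be the field of meromorphic functions on a domain of $\C^n$. Every non-zero differentially finitely generated $K$-algebra has a $K$-homomorphism to the field of meromorphic functions on a subdomain.
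\end{itemize}
\end{Lemma}
\begin{proof}
Item (a) is the differential Chevalley theorem \cite[Theorem 3.1]{Ros08}. Item (b) is Ritt's theorem of zeroes \cite[Theorem 2]{PPR21}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainA}]
Set $h=\lceil\rho(n,k)\rceil$. Let $S$ be the ring of differential polynomials in the $a_i,f_{ij}$, and let $R\subset S$ be the differential $\C$-algebra generated by the coefficients of the generic sum. By Theorem~\ref{nondef}, $R$ is a ring of differential polynomials in these coefficients. Let $\Delta_1\in R$ be given by Lemma~\ref{diffalg}(a).

Let $\omega$ be a form with $\Delta_1(\omega)\not\equiv0$, and let $K$ be the field of meromorphic functions on an arbitrary subdomain $U'\subset U$. Then $\omega$ defines a homomorphism $R\to K$ that does not kill $\Delta_1$. So the equation
$$\omega=\sum_{i=1}^ha_i\,df_{i1}\wedge\dots\wedge df_{ik}$$
has a solution in a differentially closed extension of $K$. By Lemma~\ref{diffalg}(b) it has a meromorphic solution on a subdomain of $U'$, and hence a holomorphic one on a smaller subdomain.

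Since $(h-1)(k+1)<\binom nk$, the coefficients of the generic sum of $h-1$ monomials satisfy a non-zero differential relation $\Delta_2$. The theorem holds with $\Delta=\Delta_1\Delta_2$.
\end{proof}

Closed forms are reduced to forms of degree one less, in one variable less. We denote by $\iota$ the contraction with $\partial/\partial x_n$.

\begin{Proposition}\label{closed}
Let $\omega$ be the generic sum of $h$ closed monomials of degree $k\geq2$. Then some $\min\{hk,\binom{n-1}{k-1}\}$ coefficients of $\iota\omega$ are independent.
\end{Proposition}
\begin{proof}
Write $x=(x',t)$, and let $d'$ be the differential in $x'$. For polynomials $a_i,f_{ij}$ in $(x',\tau)$ set
$$\psi=\sum_{i=1}^ha_i\,d'f_{i1}\wedge\dots\wedge d'f_{i,k-1}.$$
Apply Theorem~\ref{nondef} to $(n-1,k-1)$ with the further variable $\tau$. We get a set $\mathcal S$ of $\min\{hk,\binom{n-1}{k-1}\}$ coefficients such that no non-zero differential relation among them holds for all $\psi$.

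Suppose that the same coefficients of $\iota\omega$ satisfy a relation $\Theta\neq0$. Specialize the functions of the $i$-th closed monomial to
$$e^ta_i(x',\varepsilon t),\ f_{i1}(x',\varepsilon t),\ \dots,\ f_{i,k-1}(x',\varepsilon t).$$
Then $\iota\omega=e^t(\psi+\varepsilon\chi)(x',\varepsilon t)$, for a form $\chi$ that does not depend on $\varepsilon$.

Let $\Theta_\varepsilon$ be obtained from $\Theta$ by substituting $1+\varepsilon\partial_\tau$ for $\partial_t$. The substitution is invertible for $\varepsilon\neq0$, so $\Theta_\varepsilon$ is a non-zero polynomial in $\varepsilon$. Moreover $\Theta_\varepsilon(\psi+\varepsilon\chi)$ vanishes at the origin. Hence the lowest non-zero coefficient of $\Theta_\varepsilon$ vanishes on every $\psi$ at the origin, and by translation everywhere. This contradicts the choice of $\mathcal S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB}]
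Set $h=\lceil\frac1n\binom nk\rceil=\lceil\frac1k\binom{n-1}{k-1}\rceil$, and let $\omega=\sum_i df_{i1}\wedge\dots\wedge df_{ik}$ be the generic sum of $h$ closed monomials. We claim that every differential relation satisfied by $\omega$ holds for all closed forms.

Let $\theta$ be a $(k-2)$-form whose coefficients are new differential indeterminates, and set
$$\eta=d\theta+\sum_if_{i1}\,df_{i2}\wedge\dots\wedge df_{ik}.$$
The differential field generated by the coefficients of $\eta$ contains the $\binom{n-1}{k-1}$ coefficients of $\iota\omega=\iota\,d\eta$, which are independent by Proposition~\ref{closed}. It also contains the $\binom{n-1}{k-2}$ coefficients of $\iota\eta$. These are independent over the differential field of the $f_{ij}$, because $\iota\,d\theta=\partial_n\theta$ when $\iota\theta=0$.

This field therefore has differential transcendence degree $\binom n{k-1}$, so the coefficients of $\eta$ are independent. A relation satisfied by $\omega=d\eta$ thus holds for all exact forms, and the claim follows from the Poincar\'e lemma.

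By the claim, every closed holomorphic form defines a homomorphism from the differential $\C$-algebra $R$ generated by the coefficients of $\omega$. We obtain $\Delta_1\in R$ and the decomposition exactly as in the proof of Theorem~\ref{mainA}.

For sums of $h-1$ closed monomials, the coefficients of the contraction with $\partial/\partial x_n$ satisfy a non-zero relation $\Delta_2$, since $(h-1)k<\binom{n-1}{k-1}$. By Proposition~\ref{closed}, $\Delta_2$ is non-zero in the domain $R$. We take $\Delta=\Delta_1\Delta_2$.
\end{proof}

\section{Identifiability of sums of monomials}\label{sec3}

We now turn to Theorem~\ref{mainC}, and we treat its two cases together. Assume that $2\leq k\leq n-2$ and set $g=k(n-k)$.

\begin{Notation}
For monomials set $\kappa=k+1$, $p=k$ and $h_0=\lfloor\frac1{k+1}\binom nk\rfloor$. For closed monomials set $\kappa=k$, $p=k-1$ and $h_0=\lfloor\frac1n\binom nk\rfloor$.

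Let $u_1,\dots,u_{h_0}$ be $\kappa$-tuples of differential indeterminates, let $\omega_i$ be the monomial defined by $u_i$, and let $F$ be the differential field generated by the $u_i$ over $\C$. Let $Q_F$ be the skew field of fractions of $D=F[\partial_1,\dots,\partial_n]$. Set $V_F=V\otimes F$ and
$$E_i=\langle df_{i1},\dots,df_{ik}\rangle\subset V_F .$$
We denote by $L_i$ the linearization of $\omega_i$, a matrix over $D$, and by $T_i\subset\Lambda^kV\otimes Q_F$ the span of its $\kappa$ columns.
\end{Notation}

As in \cite{Joh69}, the module of K\"ahler differentials $\Omega_{F/\C}$ is the free left $D$-module on the differentials of the indeterminates. The rows of $L_i$ express the K\"ahler differentials of the coefficients of $\omega_i$ in this basis.

By Theorem~\ref{nondef} and Proposition~\ref{closed}, some $h_0\kappa$ coefficients of $\sum_{i\leq h_0}\omega_i$ are independent, so their K\"ahler differentials are linearly independent over $D$. Thus $(L_1|\cdots|L_{h_0})$ has rank $h_0\kappa$, and
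\begin{equation}\label{direct}
\text{the sum }T_1+\dots+T_{h_0}\text{ is direct.}
\end{equation}

\begin{Definition}
For $w\in\Lambda^pV_F$ let $J(w)\in\Lambda^kV\otimes D$ be the operator $v\mapsto vw$ in the case of monomials, and $v\mapsto d(vw)$ in the case of closed monomials. For $m\leq h_0$ consider the $F$-vector space
$$M_m=\{w\in\Lambda^pV_F \mid J(w)\in T_1+\dots+T_m\}.$$
The \emph{contact locus} $\Gamma_m\subset\Gr(k,V_F)$ is the closed subscheme defined by the condition $\Lambda^pE\subset M_m$.
\end{Definition}

The columns of $L_i$ show that $J(\Lambda^pE_i)\subset T_i$. Hence $E_1,\dots,E_m\in\Gamma_m$.

\begin{Lemma}\label{intrinsic}
Let $K$ be the differential field generated over $\C$ by the coefficients of $\omega=\omega_1+\dots+\omega_m$. Then $M_m$ is cut out by linear equations over $K$ that depend only on $\omega$, and not on its decomposition.
\end{Lemma}
\begin{proof}
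We have $w\in M_m$ if and only if $AJ(w)=0$ for every row $A$ over $D$ with $AL_1=\dots=AL_m=0$. Such rows are the $F$-linear relations in $\Omega_{F/\C}$ among the K\"ahler differentials of the derivatives of the coefficients of $\omega$.

In characteristic zero the map $F\otimes_K\Omega_{K/\C}\to\Omega_{F/\C}$ is injective. So it is enough to consider the rows $A$ that are $K$-linear relations in $\Omega_{K/\C}$, and these depend only on $\omega$. Write $A$, or $A\circ d$ in the closed case, as $\sum_\nu\partial^\nu A_\nu$ with rows $A_\nu$ over $K$. Then $AJ(w)=0$ means that $A_\nu w=0$ for all $\nu$.
\end{proof}

\begin{Lemma}\label{one}
If $w\in V_F\wedge\Lambda^{p-1}E_1$ and $J(w)\in T_1$, then $w\in\Lambda^pE_1$.
\end{Lemma}
\begin{proof}
Consider monomials first. Let $X_1,\dots,X_{n-k}$ be a basis of the vector fields annihilated by $E_1$, regarded as elements of $D$, and choose $\theta_1,\dots,\theta_{n-k}\in V_F$ dual to them. Let $e_{j\nu}$ be obtained from $df_{11}\wedge\dots\wedge df_{1k}$ by replacing $df_{1j}$ with $\theta_\nu$.

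Modulo $\Lambda^kE_1$, the column of $L_1$ corresponding to $f_{1j}$ is $\sum_\nu e_{j\nu}a_1X_\nu$, and $w=\sum e_{j\nu}w_{j\nu}$ with $w_{j\nu}\in F$. Hence there are $b_j\in Q_F$ with $w_{j\nu}=a_1X_\nu b_j$ for all $j,\nu$. If $b_j\neq0$, then $w_{j1}$ and $w_{j2}$ are non-zero and
$$w_{j1}^{-1}a_1X_1=b_j^{-1}=w_{j2}^{-1}a_1X_2 .$$
This is absurd, as $X_1,X_2$ are linearly independent over $F$. So all the $w_{j\nu}$ vanish.

For closed monomials, every column of $L_1$ is zero modulo $V_F\wedge\Lambda^{k-1}E_1$. The same then holds for $J(w)$ and for its symbol $\zeta\mapsto\zeta\wedge w$. Hence the class of $w$ in $(V_F/E_1)\otimes\Lambda^{k-2}E_1$ is killed by the wedge product with every element of $V_F/E_1$. Since $n-k\geq2$, this class is zero.
\end{proof}

\begin{Proposition}\label{isolated}
If $h\leq h_0-g$, then $E_1,\dots,E_h$ are isolated points of $\Gamma_h$.
\end{Proposition}
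\begin{proof}
By symmetry it is enough to consider $E_1$. The tangent space of $\Gamma_m$ at $E_1$ is
$$C_m=\{\varphi\in\Hom(E_1,V_F/E_1)\mid\varphi\cdot\Lambda^pE_1\subset M_m\},$$
where $\varphi$ acts as a derivation and the result is defined modulo $\Lambda^pE_1$.

Suppose that $C_h\neq0$. Then $C_h\subset\dots\subset C_{h_0}$ is a chain of at least $g+1$ non-zero subspaces of a space of dimension $g$. So $C_m=C_{m+1}$ for some $h\leq m<h_0$.

For $2\leq l\leq m+1$, consider the automorphism of $F$ that exchanges $u_l$ and $u_{m+1}$. It preserves $C_{m+1}$, and it carries $C_m$ to the space defined in the same way from the $T_i$ with $i\leq m+1$ and $i\neq l$. Therefore every $\varphi\in C_m$ satisfies
$$J(\varphi\cdot\Lambda^pE_1)\subset\bigcap_{l=2}^{m+1}\ \sum_{i\leq m+1,\ i\neq l}T_i=T_1,$$
where the equality follows from \eqref{direct}. Lemma~\ref{one} gives $\varphi\cdot\Lambda^pE_1\subset\Lambda^pE_1$, that is $\varphi=0$. This contradicts $C_m\neq0$.
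\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainC}]
Let $\omega=\widetilde\omega_1+\dots+\widetilde\omega_h$ be a second decomposition on a subdomain. We work in an algebraic closure of the field of meromorphic functions on this subdomain. By hypothesis we may identify the functions defining $\omega_i$ with $u_i$. Let $F_h$ be the differential field generated by $u_1,\dots,u_h$.

Some $h\kappa$ coefficients of $\omega$ are independent, so the $h\kappa$ functions defining the $\widetilde\omega_j$ are independent too. The preceding results thus apply to both decompositions. By Lemma~\ref{intrinsic} they have the same contact locus $\Gamma_h$, which is defined over $F_h$. By Proposition~\ref{isolated}, the $k$-planes $\widetilde E_j$ of the $\widetilde\omega_j$ are isolated points of $\Gamma_h$.

Set $z_i=a_i$ for monomials and $z_i=f_{i1}$ for closed monomials. The torus $(\C^*)^h$ acts by differential automorphisms, rescaling the $z_i$ and fixing the other indeterminates. It multiplies the columns of each $L_i$ by constants, so it preserves $M_h$. By the uniqueness of the reduced echelon form, $M_h$ and $\Gamma_h$ are defined over the fixed field $F^0\subset F_h$.

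It follows that the isolated points $\widetilde E_j$ are defined over the algebraic closure $\overline{F^0}$. The same then holds for the linear space $\Pi=\langle\widetilde\omega_1,\dots,\widetilde\omega_h\rangle$, which contains
$$\omega=\sum_{i=1}^hz_i\cdot\frac{\omega_i}{z_i}.$$
The vectors $\omega_i/z_i$ are defined over $F^0$, and the $z_i$ are algebraically independent over $\overline{F^0}$. Applying the equations of $\Pi$ to $\omega$, we get $\omega_i\in\Pi$ for every $i$.

The $[\omega_i]$ are $h$ generic points of the Grassmannian in its Pl\"ucker embedding, so they are linearly independent and they span $\Pi$. By the trisecant lemma \cite[Proposition 2.6]{CC02}, the span of $h$ general points of an irreducible non-degenerate variety of codimension at least $h$ contains no other point of the variety. This applies here, since $h+g\leq h_0<\binom nk$.

Hence, after reordering, $\widetilde\omega_i$ is proportional to $\omega_i$ for each $i$. The two sums are equal and the $\omega_i$ are linearly independent, so $\widetilde\omega_i=\omega_i$.
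\end{proof}

\section{Applications to polyvector fields and symmetric differentials}\label{sec4}

In the next two statements ``general'' has the same meaning as for forms, and ``locally'' means near every point of a dense open set.

\subsection{Polyvector fields}
Call a $q$-vector field \emph{integrable} if, away from its zeros, it is decomposable and its $q$-planes are tangent to a foliation. For $q=2$ these are the Poisson structures of rank at most two.

\begin{Corollary}
Let $1\leq q\leq n-1$. A general holomorphic $q$-vector field in $n$ variables is locally a sum of $\lceil\frac1q\binom n{q-1}\rceil$ integrable ones, and of no fewer. In particular, a general bivector field is locally a sum of $\lceil n/2\rceil$ Poisson structures of rank two.
\end{Corollary}
\begin{proof}
By the Frobenius theorem, a nowhere vanishing $q$-vector field is integrable if and only if its contraction with $dx_1\wedge\dots\wedge dx_n$ is a monomial near each point. The claim is then Theorem~\ref{mainA} with $k=n-q$.
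\end{proof}

\subsection{Symmetric differentials}
Lemma~\ref{terracini} does not use skew-symmetry, and in the symmetric case the rank is easy to compute.

\begin{Proposition}
A general holomorphic symmetric differential of degree $e\geq1$ in $n$ variables is locally a sum of $\lceil\frac12\binom{n+e-1}e\rceil$ terms $a\,(df)^e$, and of no fewer.
\end{Proposition}
\begin{proof}
The blocks are now the pairs $\ell^e,\ \ell^{e-1}\nabla$. For $\gamma=0$ they are the pairs $\ell^e,\ \ell^{e-1}\lambda$ in $S^eV$.

Let $H\subsetneq S^eV$ be a subspace. A general $\ell^e$ lies outside $H$. If $H$ has codimension at least two, the map $\ell\mapsto[\ell^e]\in\mathbb P(S^eV/H)$ is not constant, so its differential is non-zero and a general block is linearly independent modulo $H$.

Hence $h$ general blocks have rank $\min\{2h,\dim S^eV\}$ for $\gamma=0$, and by Lemma~\ref{spec}(a) also for general $\gamma$. The proofs of Lemma~\ref{terracini} and Theorem~\ref{mainA} now apply without change.
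\end{proof}

\begin{Remark}
For $e=2$, a general holomorphic metric is locally a sum of $\lceil n(n+1)/4\rceil$ terms $a\,(df)^2$. When $n=3$ this is the classical existence of orthogonal coordinates, which also holds for smooth metrics \cite{DY84}.
\end{Remark}

\end{document}
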